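\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{example}[lemma]{Example}
\newtheorem{theorem}{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\proofend}{$\Box$\bigskip}
\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ath}{\operatorname{artanh}}
\def\proof{\paragraph{Proof.}}

\begin{document}

\title{On the Birkhoff conjecture for outer billiards, chains of reflections and complex singularities of the table}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction} \label{intro}

Let $\gamma$ be an oval, that is, a simple closed $C^\infty$ plane curve of positive curvature. Two tangent lines to $\gamma$ pass through every exterior point. The orientation of $\gamma$ singles out one of them, and the outer billiard map $T$ reflects the point in the point of tangency; see \cite{Tab1} for a survey.

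If $\gamma$ is an ellipse, the concentric homothetic ellipses are invariant under $T$. Call an oval {\it integrable} if every exterior point sufficiently close to it lies on an invariant simple closed curve surrounding it. No smoothness of these curves is assumed, and the collar that they fill may be arbitrarily thin. The outer version of the Birkhoff conjecture, formulated in \cite{Tab2} for a foliated collar, says that {\it only ellipses are integrable}.

One invariant curve is far from enough. Extending the sub-Riemannian method of Baryshnikov and Zharnitsky \cite{BZh}, Genin and Tabachnikov \cite{GT} found, for every period, an infinite-dimensional family of tables with an invariant curve consisting of periodic points. They asked whether such curves can coexist when the table is not an ellipse. Integrability is the extreme case of coexistence, in which all small rational rotation numbers occur at once.

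Two cases of the conjecture have been settled. Tabachnikov \cite{Tab2}, under a non-degeneracy assumption, and Glutsyuk and Shustin \cite{GSh}, in general, proved it for outer billiards with a polynomial first integral. Bialy \cite{Bi2} proved it when the whole exterior of the table is foliated by invariant curves. More is known for inner billiards: see \cite{Bi1,BM} for global results and \cite{ADK,DR,KS} for perturbations of ellipses. Two recent preprints of OpenAI \cite{OA1,OA2} give a proof of the inner conjecture for a thin collar. Their theorem does not apply to outer billiards.

In this paper we prove the outer conjecture, for a thin collar, for all ovals outside one class that is described by its complex singularities. We assume no symmetry, no closeness to an ellipse, and nothing about the form of a first integral. First, an integrable oval is real analytic (Theorem \ref{analytic}), and its outer billiard map is analytically conjugate to a shear up to the boundary (Theorem \ref{conj}). Our main result, Theorem \ref{main}, is then as follows.

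\medskip
{\it If an integrable oval is not an ellipse, then its affine parameterization is holomorphic in a strip of finite width, it cannot be continued through any point of the boundary of this strip, and the affine curvature grows toward this boundary with an order between $2$ and an absolute constant.}
\medskip

In particular, {\it the conjecture holds for all algebraic ovals and for all ovals that can be parameterized by entire or meromorphic functions} (Theorem \ref{entire}).

\begin{example}
{\rm If the support function of an oval is a trigonometric polynomial, then the oval is integrable only if it is a circle. Neither the quartic $x^4+y^4+x^2+y^2=1$ nor the oval with the support function $\exp(\frac{1}{20}\cos 3\alpha)$ is integrable.}
\end{example}

The plan of Sections \ref{closed}--\ref{wall} is modeled on \cite{OA1,OA2}, and Theorems \ref{analytic}--\ref{nopatch} are outer counterparts of steps of that proof. The following ideas are borrowed from there: testing the $q$-th harmonic of the table by $q$-gons (Lemma \ref{row} parallels Proposition 2.4 of \cite{OA2}; see also \cite{ADK}); using first derivatives at the resonances in a Newton scheme; recovering a chain of reflections algebraically from its ends by letting the reflection points coalesce; and using this to control monodromy. No result of \cite{OA1,OA2} is assumed. In Section \ref{sing} we combine these theorems with Hartogs' lemma and with a rescaling in the spirit of Wiman and Valiron \cite{Ha}.

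We do not prove the conjecture in full. What remains is the following problem: {\it can an oval be integrable if its affine curvature has a natural boundary and grows there with a finite order, not less than two?}

\section{The outer billiard map in the affine parameter} \label{affine}

We write $[\ ,\ ]$ for the determinant. Give $\gamma$ its affine parameter $\phi$, so that $[\gamma',\gamma'']=1$. After a dilation, the period is $2\pi$. One has $\gamma'''=-k\gamma'$, where $k$ is the affine curvature. An oval with constant $k$ is an ellipse.

Set $P(\phi,r)=\gamma(\phi)+r\gamma'(\phi)$. The map $T$ takes $P(\phi,-r)$ to $P(\phi,r)$, and we write $T(\phi,r)=(\phi_1,r_1)$, where
$$
P(\phi_1,-r_1)=P(\phi,r).
$$
This also defines $T$ for negative $r$, and the involution $r\mapsto -r$ conjugates $T$ to $T^{-1}$. If $S(\phi,\phi_1)$ is the area between the arc and its two tangent segments, then
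\begin{equation} \label{exact}
dS=\tfrac12 r_1^2\,d\phi_1-\tfrac12 r^2\,d\phi.
\end{equation}
In particular, $T$ preserves the form $r\,d\phi\wedge dr$. For small $r$, all this makes sense for any periodic function $k$, whether or not the curve closes up.

\begin{lemma} \label{step}
One has
$$
T(\phi,r)=\bigl(\phi+2r+r^3a(\phi,r),\ r+r^4b(\phi,r)\bigr).
$$
There is an absolute constant $c$ such that, for small $r$, the derivatives of $a,b$ of order at most $3$ are bounded in terms of the derivatives of $k$ of order at most $c$. The same holds for complex $(\phi,r)$ if $k$ is holomorphic in the disc of radius $3|r|$ about $\phi$ and $r^2k$ is small there. Moreover, $|a|\le C\sup|k|$ and $|b|\le C\sup|k'|$, the suprema being taken over this disc. If $k=-\lambda^2$ is constant, then
\begin{equation} \label{hyperbola}
T(\phi,r)=\bigl(\phi+2\lambda^{-1}\ath(\lambda r),\ r\bigr).
\end{equation}
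\end{lemma}

\proof Formula (\ref{hyperbola}) is a direct computation. Up to an affine map, the curve $\sigma\mapsto\gamma(\phi+r\sigma)$ is determined by the function $\kappa(\sigma)=r^2k(\phi+r\sigma)$. If $\kappa=0$, it is a parabola, and the next point of tangency is the simple root $\sigma=2$ of the tangency equation. By the implicit function theorem, $(\phi_1-\phi)/r$ and $r_1/r$ depend smoothly on $(\phi,r)$ and, in the holomorphic case, holomorphically on $\kappa$. The first ratio equals $2$ when $\kappa=0$, and the second equals $1$ when $\kappa$ is constant. The estimates follow.
\proofend

By Birkhoff's theorem on twist maps (see \cite{KH}), an invariant curve surrounding the table is a graph $r=r(\phi)$. Hence an integrable oval has the following {\it closing property}:
\begin{equation} \label{closing}
\mbox{if $|r|$ is small and $T^q(\phi,r)=(\phi+2\pi p,\tilde r)$ with $p,q$ integers, then $\tilde r=r$.}
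\end{equation}
This is the only consequence of integrability that we use. From now on, $\gamma$ is an integrable oval.

\section{Closed polygons and analyticity} \label{closed}

Denote by $\hat f_m$ the Fourier coefficients of a periodic function $f$. Let $f$ be real, and consider the map $T$ with the curvature $f$ in place of $k$. We shall see that, for large $q$ and every $x$, there is a unique orbit segment $(\phi_j,r_j)$ with $\phi_0=x$, $\phi_q=x+2\pi$ and $qr_0$ close to $\pi$. Set
$$
W(x)=\sum_{j=0}^{q-1}S(\phi_j,\phi_{j+1}),\qquad C_q(f)=-\frac{q^4}{6\pi}\,\widehat W_q.
$$
Clearly, $C_q(0)=0$. By (\ref{exact}), $W'=(r_q^2-r_0^2)/2$, so (\ref{closing}) gives $C_q(k)=0$ for large $q$.

\begin{lemma} \label{row}
For every $B$ there is $K$ with the following property. Let $\sigma\ge0$, and let $f$ and its first $c$ derivatives be bounded by $B$ for $|\im x|\le\sigma$, with $f$ holomorphic in this strip if $\sigma>0$. Then, for $q\ge K$, the derivative of $C_q$ at $f$ in the direction $g$ equals $\widehat{(bg)}_q$, where $b$ does not depend on $g$ and
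$$
|b-1|+|b'|\le K/q\quad{\rm for}\quad |\im x|\le\max(\sigma-K/q,0).
$$
\end{lemma}

\proof In the coordinates $(\phi,qr)$, the map $T$ differs from a linear shear by $O(q^{-3})$ in the $C^3$ norm. So its first $q$ iterates differ from those of the shear by $O(q^{-2})$. Solving $\phi_q=x+2\pi$ for $r_0$, we get $\phi_j=x+2\pi j/q+O(q^{-2})$ and $\delta_j=\phi_{j+1}-\phi_j=2\pi/q+O(q^{-3})$ in the $C^2$ norm. For complex $x$, only the values of $f$ within $O(1/q)$ of the horizontal line through $x$ are used.

By scaling, $S(\phi_j,\phi_{j+1})=\delta_j^3{\cal S}(\kappa_j)$, where $\kappa_j(s)=\delta_j^2f(\phi_j+s\delta_j)$ and ${\cal S}$ is an analytic functional near zero in $C[0,1]$. By variation of constants, its derivative is given by a continuous kernel $G_\kappa(s)$, analytic in $\kappa$. The sum $W$ is stationary in $\phi_1,\dots,\phi_{q-1}$, so its variation is
$$
\sum_j\delta_j^5\int_0^1G_{\kappa_j}(s)\,g(\phi_j+s\delta_j)\,ds.
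$$
Multiply by $e^{-iqx}$, integrate, and change the variable from $x$ to $z=\phi_j+s\delta_j$. In the $C^1$ norm, $e^{-iqx}dx/dz=e^{-iqz}e^{2\pi is}(1+O(1/q))$. This gives the lemma, provided that
$$
\int_0^1G_0(s)e^{2\pi is}ds=-3/(2\pi)^4.
$$
To check this, consider the graph of $s^2/2+\eps u(s)$ over $[0,1]$, where $u$ is 1-periodic with zero mean. To first order, its affine length is $1$, its affine curvature is $\eps u''''/3$, and the area $S$ changes by $-\eps u(0)$. It remains to take $u=\cos2\pi s$ and $u=\sin 2\pi s$.
\proofend

\begin{theorem} \label{analytic}
An integrable oval is real analytic.
\end{theorem}

\proof Let $A=2c+6$, and choose $B$ such that $3|\hat k_m|\le B(1+|m|)^{-A}$ for all $m$. The constants $C$ below depend only on $B$. Let $N$ be large, $\sigma=1/N$, and $w_m=B(1+|m|)^{-A}e^{-\sigma|m|}$. Then $|\hat k_m|\le w_m$ for $|m|<N$. We assume this inequality for $|m|<n$, where $n\ge N$, and prove it for $|m|=n$.

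Let $M=\max_{|m|\ge n}|\hat k_m|$ be attained at $m=q\ge n$. Let $f$ be the sum of the harmonics of $k$ with $|m|<n$, and $f_0$ the sum of the harmonics of $f$ with $|m|\le q/2$. We integrate Lemma \ref{row} along the segments from $0$ to $f_0$, from $f_0$ to $f$, and from $f$ to $k$.

By convexity, $q^{2m/q}\le1+2m$ for $0\le m\le q/2$. Hence $f_0$ and its first $c$ derivatives are bounded by $C$ for $|\im x|\le\sigma+(A+1)q^{-1}\log q$. It follows that $|C_q(f_0)|\le Cw_q/q$.

On the second segment we use the strip $|\im x|\le\sigma$. The $C^1$ bound implies that $\sum_{|l|\le2q}|\widehat{(b-1)}_l|e^{\sigma|l|}\le C/q$. The harmonics of $f-f_0$ satisfy $q/2<|m|<q$, so $|C_q(f)-C_q(f_0)|\le Cw_q/q$.

On the third segment we use the real line and get $|C_q(k)-C_q(f)-\hat k_q|\le CM/q$. Since $C_q(k)=0$, we conclude that $M\le C(w_n+M)/N$. For large $N$, this gives $M\le w_n$. Thus $k$ is analytic, and so is $\gamma$.
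\proofend

Let $\Theta(x,t)=(x+2t,t)$.

\begin{theorem} \label{conj}
There is a real analytic map $U=(\phi,r)$, defined near $\R\times\{0\}$, such that $T\circ U=U\circ\Theta$. The functions $\phi-x=O(t^2)$ and $r=t+O(t^3)$ are $2\pi$-periodic in $x$. The first is even in $t$ and the second is odd.
\end{theorem}

\proof We start with Lazutkin's normalization \cite{La}. Suppose that, in some coordinates, the leading part of $T-\Theta$ is $(t^jf(x),t^{j+1}g(x))$ with $j\ge3$. Then $g$ has zero mean by (\ref{exact}), and the substitution $(x+t^{j-1}a(x),t+t^jb(x))$ with $2b'=g$, $2a'=2b+f$ increases $j$. Thus we can make $T-\Theta=O(t^m)$ for any given $m$.

Next we describe one step of a Newton scheme. Let $D_s=\{|\im x|<s,\ |t|<s/2\}$ and $D'_s=D_s\cap\Theta^{-1}D_s$. Suppose that a real holomorphic change of variables $U$ in $D_s$, close to the identity, brings $T$ to the form $F=\Theta+(f,g)$ with $|f|,|g|\le\eps$ in $D'_s$. Fix $\delta\le s/100$ and let $Q=\delta^{-1}\log(1/\eps)$. The sign $\lesssim$ means an inequality up to a factor $CQ^C$, where $C$ is absolute, and $\eps$ is assumed to be much smaller than the reciprocal of such a factor. The Fourier coefficients in $x$ satisfy
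$$
|f_n(t)|,\ |g_n(t)|\le\eps e^{-|n|s}E_n(t),\qquad E_n=\max(1,|e^{2int}|).
$$

Let $q=|n|\in[1,Q]$ and $t_*=\pi p/q$, with $|t_*|<s/2-\delta$. For $|\im x|<s-\delta$ and $|t-t_*|<\delta/(8Q)$, one has $F^q=\Theta^q+(f^*,g^*)$ where, up to errors $\lesssim\eps^2$,
$$
g^*=\sum_{j=0}^{q-1}g\circ\Theta^j,\qquad f^*=\sum_{j=0}^{q-1}\bigl(f+2(q-1-j)g\bigr)\circ\Theta^j.
$$
For every real $x$, the intermediate value theorem gives $t$ with $|t-t_*|\lesssim\eps$ such that the original coordinate $\phi$ increases by $2\pi p$ in $q$ steps. By (\ref{closing}), this point is periodic. Therefore the analytic curve $2qt+f^*=2\pi p$ consists of $q$-periodic points. At these points $dF^q$ has determinant $1$ and an eigenvalue $1$, hence trace $2$. So $g^*=f^*_x+g^*_t=0$ on this curve, for complex $x$ as well. Taking the $n$-th harmonic, we get
\begin{equation} \label{reson}
|g_n(t_*)|+|g_n'(t_*)+inf_n(t_*)|\lesssim\eps^2e^{-|n|(s-2\delta)}.
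\end{equation}

The linearized conjugacy equations are $b\circ\Theta-b=g$ and $a\circ\Theta-a=2b+f$. For $0<|n|\le Q$, they give
$$
b_n=\frac{g_n}{e^{2int}-1},\qquad a_n=\frac{2b_n+f_n}{e^{2int}-1}.
$$
The coefficients of the principal parts of $a_n,b_n$ at the poles $t_*$ are combinations of the two quantities in (\ref{reson}). Subtract these principal parts. The resulting holomorphic functions are $\lesssim\eps e^{-|n|(s-2\delta)}$, and they solve the equations with errors $\lesssim\eps^2e^{-|n|(s-2\delta)}E_n$. Indeed, this is clear at distance at least $\delta/Q$ from the poles, where $E_n\lesssim|e^{2int}-1|$, and near the poles it follows from the maximum principle.

Put $a_0=0$, $b_0=-f_0/2$, drop the harmonics with $|n|>Q$, and conjugate $F$ by $(x+a,t+b)$. In $D'_{s-10\delta}$ we obtain the map $\Theta+(0,g_0(t))$, up to an error $\lesssim\eps^2$. Let $I(t)$ be the integral of $r^2d\phi/4\pi$ over a closed curve $t={\rm const}$. By (\ref{exact}), the integral over the image of this curve is the same, so $|g_0I'|\lesssim\eps^2$. Since $I'$ is close to $t$, the maximum principle gives $|g_0|\lesssim\eps^2$. Thus the new error in $D'_{s-20\delta}$ is $\lesssim\eps^2$.

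Start with a small $s_0$ and $\eps_0=O(s_0^m)$, where $m$ is large, and take $\delta_j=2^{-j}s_0/200$. Then $\eps_{j+1}\le\eps_j^{3/2}$, and the changes of variables converge in $D_{s_0/2}$.

The conjugacy is unique up to a shift of $x$ by a function of $t$. Normalize it so that $\phi-x$ has zero mean in $x$. The parity then follows from the reversibility of $T$, and the leading terms follow from Lemma \ref{step}.
\proofend

Define a map $Z$ to the plane by
\begin{equation} \label{Z}
Z(x\pm t,t)=\gamma(\phi(x,t))\pm r(x,t)\gamma'(\phi(x,t)).
\end{equation}
The two signs agree by Theorem \ref{conj}. The map $Z$ is even in $t$, and $Z(x,0)=\gamma(x)$. Its Jacobian is $\Theta$-invariant, so it depends on $t$ only:
\begin{equation} \label{jac}
[Z_x,Z_t]=-t+O(t^3).
\end{equation}

\section{Chains of outer billiards are rigid} \label{chains}

Set $Z_s(x,t)=Z(x+2st,t)$. A {\it chain} is a sequence of local maps $Y_0,\dots,Y_N$ from the $(x,t)$-plane to $\C^2$ such that
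\begin{equation} \label{link}
[Y_j-Y_{j-1},\,dY_j+dY_{j-1}]=0,\qquad j=1,\dots,N.
\end{equation}
These are the equations of the dual Birkhoff distribution of \cite{GT}, written for open polygons. The maps $Z_0,\dots,Z_N$ form a chain: one has $Z_{j-1}=P(\phi_j,-r_j)$ and $Z_j=P(\phi_j,r_j)$, where now $(\phi_j,r_j)=U(x+(2j-1)t,t)$. For $t\ne0$, the mid-point of the $j$-th side of a nearby chain traces a curve, and $Y_j$ is the image of $Y_{j-1}$ under the outer billiard map about this curve.

Fix $N$. Let $\Pi\subset\C^2$ be a small ball about the origin, and let $\Pi^*=\Pi\setminus\{t=0\}$. In $\Pi^*$, the functions $r_j$ do not vanish, and the forms $d\phi_j$ are pairwise independent. Hence the symmetric powers $(d\phi_j)^i$, $j=1,\dots,N$, are linearly independent for each $i\ge N$.

\begin{lemma} \label{rigid}
Let $Y^\eps_0,\dots,Y^\eps_N$ be a holomorphic family of chains, defined near a point of $\Pi^*$, such that $Y^0_j=Z_j$, $Y_0^\eps=Z_0$ and $Y_N^\eps=Z_{N+a\eps}$. Then $a=0$ and $Y_j^\eps=Z_j$ for all $j$.
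\end{lemma}

\proof Write the $j$-th curve as $\gamma+f_j\gamma''$ with $f_j=\sum_{n\ge1}\eps^nf_{j,n}(\phi)$, and let $T_j^\eps$ be its outer billiard map. Then
\begin{equation} \label{compos}
T_N^\eps\circ\dots\circ T_1^\eps\circ Z_0=Z_{N+a\eps}.
\end{equation}

We first show, by induction on $n$, that $f_{j,n}$ extends to $\phi_j(\Pi)$. Let $M_j$ and $V_j$ be the half-sum and the half-difference of $Y_j$ and $Y_{j-1}$, and let a dot denote $\partial/\partial\eps$. Equations (\ref{link}) imply
$$
[\dot Y_N,dY_N]-[\dot Y_0,dY_0]=-2\,d\sum_j[V_j,\dot M_j].
$$
The terms of order $\eps^{n-1}$ give $d\sum r_jf_{j,n}(\phi_j)=\beta$. The form $\beta$ is expressed through the $f_{j,m}$ with $m<n$, so it is holomorphic in $\Pi^*$. As in the theory of abelian relations of webs, differentiate $N-1$ more times. This expresses $\sum r_jf_{j,n}^{(N)}(d\phi_j)^N$, and hence each $f_{j,n}^{(N)}$, through lower derivatives. So the lower derivatives satisfy a linear Pfaffian system with holomorphic coefficients, and they continue along every path in $\Pi^*$. In the coordinates $(\phi_j,t)$, the small ball $\Pi$ is convex, and $\pi_1(\Pi^*)$ is generated by a loop on which $\phi_j$ is constant. Thus $f_{j,n}$ is holomorphic in $\phi_j(\Pi)$, and (\ref{compos}) holds in all of $\Pi^*$ as an identity of power series in $\eps$.

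Suppose that $n$ is the least order for which some $f_{j,n}$ is not zero. Discard the terms of $f_j$ of order greater than $nN$; then (\ref{compos}) holds modulo $\eps^{nN+1}$. Write the points near $\gamma(0)$ as $\gamma(\psi)-\frac12y\gamma''(\psi)$. The $j$-th curve is $y+2f_j=0$. With $\rho=\sqrt{y+2f_j}$, the map $T_j^\eps$ is holomorphic in $(\psi,\rho,\eps)$ and has the form
$$
\psi\mapsto\psi+\rho\,\bigl(2+O(\rho)+O(\eps^n)\bigr),\qquad y\mapsto y+\rho\,\bigl(O(\rho^2)+O(\eps^n)\bigr).
$$
Substitute $y=\lambda^{2n}$ and $\eps=\lambda^2e$, and compare the increments of $\psi$ on the two sides of (\ref{compos}). Dividing by $2\lambda^n$ and letting $\lambda\to0$, we get
$$
\sum_{j=1}^N\sqrt{1+2e^nf_{j,n}(\psi)}=N+O(e^{nN+1}).
$$
So the first $N$ power sums of the numbers $f_{j,n}(\psi)$ vanish, and these numbers are all zero. This is a contradiction. Thus all $f_j$ vanish, and the lemma follows.
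\proofend

Let $K_N$ be the field generated over $\C$ by the coordinates of $Z_0$ and $Z_N$ and all their partial derivatives. Call two collections of maps {\it equivalent}, and write $\sim$, if they satisfy the same polynomial differential equations with constant coefficients.

\begin{proposition} \label{algebraic}
(i) The coordinates of $Z_1,\dots,Z_{N-1}$ are algebraic over $K_N$.

(ii) There are only finitely many integers $N'$ with $(Z_0,Z_{N'})\sim(Z_0,Z_N)$.
\end{proposition}

\proof Let $L$ be the differential field generated by the coordinates of $Z_0,\dots,Z_N$. We claim that $L$ is finitely generated over $K_N$ as a field. In the coordinates $(z_1,z_2)$ of the plane, write the line $Z_{j-1}Z_j$ as $z_2=m_jz_1-g_j(m_j)$. The point of tangency is $(g_j',m_jg_j'-g_j)$, so $L$ is generated over $K_N$ by the functions $m_j$ and $g_j^{(i)}(m_j)$. For $i\ge2$, the chain rule gives
$$
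d^iZ_N=\sum_jg_j^{(i+1)}(m_j)\,e_j\,(dm_j)^i+\dots
$$
with non-zero vectors $e_j$. These vectors, the forms $dm_j$ and the omitted terms are rational, over $K_N$, in the $m_j$ and the $g_j^{(l)}$ with $l\le i$. Since $dm_j$ is proportional to $d\phi_j$, we can solve for all the $g_j^{(i+1)}$ when $i$ is large. This proves the claim.

Write $L=K_N(\xi_1,\dots,\xi_l,\xi)$, where $\xi_1,\dots,\xi_l$ are algebraically independent over $K_N$ and $\xi$ is a root of an irreducible polynomial $Q$. Consider the hypersurface $Q=0$ in $\Pi^*\times\C^{l+1}$ near a generic point of the graph of $(\xi_1,\dots,\xi_l,\xi)$. There, any finite number of elements of $L$ become holomorphic functions on the hypersurface, and the derivations $\partial_x,\partial_t$ of $L$ become commuting vector fields. Equations (\ref{link}) are identities in $L$. Hence every integral surface of these fields gives a chain with the ends $Z_0$ and $Z_N$. Different surfaces give different chains, because the $\xi_i$ are rational in the $Z_j$ and their derivatives. By Lemma \ref{rigid}, $l=0$. This proves (i).

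Suppose that (ii) fails. Take a differential polynomial that vanishes at $(Z_0,Z_N)$, and evaluate it at $(Z_0,Z_s)$. Each Taylor coefficient in $t$ of the result is a polynomial in $s$ with infinitely many zeros, so the result vanishes for all complex $s$. Now $L=K_N[\xi]/(Q)$, and equations (\ref{link}) amount to finitely many identities in $K_N$. These remain true when $Z_N$ is replaced by $Z_{N+\eps}$. At a generic point the root $\xi$ is simple, so it deforms holomorphically with $\eps$. We get a family of chains from $Z_0$ to $Z_{N+\eps}$, contradicting Lemma \ref{rigid}.
\proofend

\section{The conjugacy does not continue through its wall} \label{wall}

For small complex $t$, let $h(t)$ be the supremum of those $y$ for which $Z$ continues meromorphically to a neighborhood of $\{0\le\im x\le y\}\times\{t\}$. We call the set $\im x=h(t)$ the {\it wall}. The number $e^{h(t)}$ is a radius of meromorphy in the variable $e^{-ix}$. By the theorem of Hartogs and Levi, $h$ is superharmonic or identically $+\infty$; see \cite{Siu}. A real interval with a countable set removed is not thin at any point of the interval \cite[Section 3.8]{Ra}. So, for real $t_0$ and any countable set $E$,
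\begin{equation} \label{thin}
\liminf_{t\to t_0,\ t\in\R\setminus E}h(t)=h(t_0).
\end{equation}

\begin{theorem} \label{nopatch}
If $t_0$ is real and $h(t_0)<\infty$, then $Z$ does not continue meromorphically to a neighborhood of any point $(x_0,t_0)$ of the wall.
\end{theorem}

\proof Suppose that it does. By (\ref{thin}), we may assume that $t_0/\pi$ is irrational. All the maps $Z_j$ are meromorphic near the connected set ${\cal E}=\{t\in\R,\ 0\le\im x<h(t)\}$, so the relations of Proposition \ref{algebraic} hold there.

Take any point of the wall over $t_0$. Its forward and backward $\Theta$-orbits come arbitrarily close to $(x_0,t_0)$, modulo $2\pi$. So $Z_{-m}$ and $Z_n$ are meromorphic near this point for some $m,n>0$. By Proposition \ref{algebraic} (i), each coordinate of $Z$ is a simple root of a polynomial whose coefficients are meromorphic near the point.

Cover the wall over $t_0$ by finitely many such neighborhoods. By (\ref{thin}), there is a nearby real $t_1$, with $t_1/\pi$ irrational, whose wall lies in these neighborhoods and such that the line $t=t_1$ meets the polar and discriminant curves of the polynomials only at smooth points and transversally. At all but finitely many points of this wall, $Z$ is holomorphic. At each remaining point, $Z$ is either meromorphic or branched along a smooth curve. By the definition of $h(t_1)$, it is branched at some point. Since the rotation is irrational, there is a point ${\bf p}$ of the wall at which $Z_1$ is branched, while $Z_0$ and all $Z_j$ with large $|j|$ are meromorphic.

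Fix a large $N$. Consider a loop that starts near the line $t=0$, goes along ${\cal E}$ almost to ${\bf p}$, turns around the branch curve, and comes back the same way. The maps $Z_0$ and $Z_{\pm N}$ return to themselves. The map $Z_1$ is algebraic over $K_N$, so it continues along a small perturbation of the loop, and it returns as a germ $Y\ne Z_1$. Analytic continuation preserves differential equations, therefore
\begin{equation} \label{equiv}
(Z_{-N},Z_0,Z_1,Z_N)\sim(Z_{-N},Z_0,Y,Z_N).
\end{equation}

We claim that either $Y=Z_{-1}$ or $Y$ is even in $t$. Near a generic point of the line $t=0$, the map $Y$ is meromorphic in $x$ and a root of $t$, and the line $Z_0Y$ depends holomorphically on these variables. By (\ref{equiv}), this map to the space of lines has rank one, and $(Z_0+Y)/2$ is the point where the line touches the envelope of the family. For $t=0$, the line passes through $\gamma(x)$, so it varies with $x$; call it $l(x)$. Thus, near a generic point, all our lines belong to the family $l(x)$.

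If $l(x)$ is tangent to $\gamma$ at $\gamma(x)$ for all $x$, then $Z_0Y$ is one of the two nearby tangents from $Z_0$ to $\gamma$. Hence $Y=Z_{\pm1}$, and so $Y=Z_{-1}$. Otherwise, at a generic point, the lines $l(x)$ are transverse to $\gamma$ and foliate a neighborhood. Then $Y$ is a meromorphic function of the point $Z_0$, and hence it is even in $t$. This proves the claim.

In both cases $(Z_{-1},Z_N)\sim(Y,Z_N)$. In the second case, this follows from $(Z_1,Z_{-N})\sim(Y,Z_{-N})$ by the substitution $t\mapsto-t$, which takes $Z_j$ to $Z_{-j}$. Together with (\ref{equiv}), this gives $(Z_1,Z_N)\sim(Z_{-1},Z_N)$. Substituting $x\mapsto x-2Nt$ and then $t\mapsto-t$, we get
$$
(Z_0,Z_{N-1})\sim(Z_0,Z_{N+1}).
$$
This holds for all large $N$, contradicting Proposition \ref{algebraic} (ii).
\proofend

\section{Complex singularities of an integrable table} \label{sing}

Let $H=h(0)\in(0,\infty]$. Since $\gamma(x)=Z(x,0)$ is real, it is meromorphic in the strip $|\im x|<H$.

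We have two ways to continue the conjugacy $U$. The equation $U\circ\Theta^j=T^j\circ U$ continues it along the lines $x+\R t$, as long as the orbits stay where $T$ is holomorphic. The other way is Hartogs' lemma, which we use in the following form.

\begin{lemma} \label{hartogs}
Let $B$ be a closed disc, and let $\chi$ be continuous in $B$ and harmonic inside. Let $F(\zeta,t)$ be holomorphic near $\{0\}\times B$. Suppose that, for each $t\in\partial B$, the function $F(\cdot,t)$ extends to $|\zeta|<e^{\chi(t)}$ with $|F|\le C$. Then $F$ extends, with the same bound, to $\{|\zeta|<e^{\chi(t)},\ t\in{\rm int}\,B\}$.
\end{lemma}

\proof The Taylor coefficients in $\zeta$ satisfy $|F_m|\le Ce^{-m\chi}$ on $\partial B$, and hence in $B$. For the bound, apply the maximum principle to $F(\lambda e^{\chi+i\tilde\chi},t)$, where $|\lambda|<1$ and $\tilde\chi$ is conjugate to $\chi$.
\proofend

We shall twice use the following consequence. If the radius is at least $a$ on the whole circle $\partial B$, and at least $b>a$ on arcs making up half of it, then at the center it is at least $\sqrt{ab}$.

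\begin{proposition} \label{natural}
The germ of $U$ at $t=0$ continues along every path along which $\gamma$ continues holomorphically. If $H<\infty$, then $\gamma$ does not continue through any point of the lines $\im x=\pm H$.
\end{proposition}

\proof Suppose that $U$ is holomorphic near $D\times\{0\}$, where $D$ is an open disc, and that $\gamma$ is holomorphic in a larger concentric disc. It suffices to continue $U$ through a given point $x_0\in\partial D$. Take $x_1$ on the radius to $x_0$, at a small distance $2a$ from it. By Lemma \ref{step}, an orbit that starts at $U(x,t)$ satisfies $\phi_j=x+2jt+O(t^2)$ as long as it stays in a compact part of the larger disc. Let $|t|$ be small, and let the line $\R t$ make an angle of at least $\pi/4$ with $\partial D$ at $x_0$. Then the orbits continue $U(\cdot,t)$ to a disc about $x_1$ whose radius $b$ does not depend on $a$. By Lemma \ref{hartogs}, $U$ is holomorphic near $(x,0)$ for $|x-x_1|<\sqrt{ab}$. For small $a$, this disc contains $x_0$.

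The second claim follows from the first and from Theorem \ref{nopatch} with $t_0=0$.
\proofend

\begin{proposition} \label{poles}
The curve $\gamma$ has no poles in the strip $|\im x|<H$.
\end{proposition}

\proof Suppose that there is a pole; by symmetry, we may take it in the upper half of the strip. Shift $x$ so that the pole is at $0$. In suitable affine coordinates, the components of $\gamma$ have distinct non-zero orders at $0$. Since $[\gamma',\gamma'']=1$, these orders are $-n$ and $n+3$ with $n\ge1$. Also, $k=O(x^{-2})$.

Let $x$ and $t/x$ be small and positive. Follow the orbit to $x$ from a fixed small positive value, where $U$ is holomorphic by Proposition \ref{natural}. Summing the errors in Lemma \ref{step}, we get $r/t-1=O(t^2/x^2)$ and $\phi-x=O(t^2/x)$. So each component of $Z$ equals that of $\gamma(x)$ times $1+O(t/x)$.

The components of $Z$ are meromorphic at the origin. Let $z_1,z_2$ be their lowest homogeneous parts. By the above, these are rational functions of degrees $-n$ and $n+3$, and $z_1(x,1)$ is asymptotic to a non-zero multiple of $x^{-n}$ at infinity. By (\ref{jac}), the Jacobian of $(z_1,z_2)$ is $-t$. Put $t=1$ and $2m_i(x)=z_i(x+1)+z_i(x-1)$. The lowest order part of (\ref{Z}) says that $m_1^{n+3}m_2^n$ is a non-zero constant, and that $z(x-1)$ lies on the tangent to this curve at $m(x)$:
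$$
z_2(x-1)=m_2(x)\left(1+\frac{n+3}{n}\Bigl(1-\frac{z_1(x-1)}{m_1(x)}\Bigr)\right).
$$

The function $z_1$ has poles. Let $x_0+1$ be one with the least real part. Then $z_1$ is finite at $x_0-1$, and $m_1$ has a pole at $x_0$. So $z_2$ vanishes at $x_0-1$ to order at least $(n+3)/n>1$. By homogeneity, both partial derivatives of $z_2$ vanish at $(x_0-1,1)$. Then the Jacobian vanishes there too, a contradiction.
\proofend

Thus $k=[\gamma'',\gamma''']$ is holomorphic in the strip. Let $\mu(y)$ be the maximum of $|k|$ for $|\im x|\le y$. We show that $\mu$ can grow neither slowly nor fast.

\begin{proposition} \label{slow}
If $H<\infty$ and $\alpha<2$, then $\mu(y)(H-y)^\alpha$ is unbounded.
\end{proposition}

\proof Suppose that it is bounded. We may assume that $\alpha>1$. Write $d=H-\im x$; then $k=O(d^{-\alpha})$ and $k'=O(d^{-\alpha-1})$. Let $|t|=\eps$ and $|\im t|=s\eps>0$, and follow the orbits upward from the real axis. Summing the errors in Lemma \ref{step} gives
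$$
|r/t-1|\le C\eps^2d^{-\alpha}/s,\qquad|\phi-x|\le C\eps^2d^{1-\alpha}/s^2.
$$
By induction along the orbit, this is valid as long as $|\phi-x|$ and $\eps$ are small compared with $d$. So it holds for $d\ge A\eps+(A\eps/s)^{2/\alpha}$, where $A$ is a large constant. Hence $H-h(t)$ is at most the smaller of this number and $H$. The mean of this bound over the circle is $O(\eps)$. Since $h$ is superharmonic, the Poisson formula gives $h(t)\ge H-C|t|$ for all small $t$.

Now fix $\beta>0$, and let $s\ge\beta$ and $\eps\to0$. At the depth $d=2A\eps$, one has $\phi-x=o(\eps)$ and $r-t=o(\eps)$. In the region $d\ge\beta\eps/2$, one has $\eps^2k\to0$, so on the scale $\eps$ the curve tends to a parabola, for which $T=\Theta$. A bounded number of further steps therefore continues $U$ to $d>\beta\eps$. By (\ref{Z}), $h(t)\ge H-\beta\eps+|\im t|$.

Combining the two bounds, we see that the mean of $h$ over $|t|=\eps$ is at least $H+\eps(2/\pi-O(\beta))$. For small $\beta$ this exceeds $h(0)$, which is impossible for a superharmonic function.
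\proofend

Fast growth leads to a model problem, which we prepare first. Set
$$
g(v)=3\int_0^vw\ath w\,dw=\sum_{n\ge0}\frac{3v^{2n+3}}{(2n+1)(2n+3)},
$$
and define $\Omega(v)=v+\dots$ by $\Omega'/\Omega=v\,g^{-2/3}$.

\begin{lemma} \label{model}
The equation $\Omega(v)=\Omega(1)e^{-i\eta/2}$ defines a function $v(\eta)$, with $0<|v|<1$, which is holomorphic near $\{\im\eta\le0\}\setminus2\pi{\mathbf Z}$. Near $\eta=0$ it continues to a sector of any opening, and in this sector $v\to1$ and $dv/d\eta$ has a finite non-zero limit. The function $v^3/g(v)$ is not single-valued around $\eta=0$.
\end{lemma}

\proof The coefficients of $g/v^3$, as a series in $v^2$, are log-convex. By Kaluza's theorem \cite{Ka}, all coefficients of the reciprocal series except the first are non-positive. The same then holds for its power $2/3$. So $v\Omega'/\Omega=1-\sum_{n\ge1} c_nv^{2n}$, where $c_n\ge0$, $c_1>0$ and $\sum c_n=1-(3/2)^{-2/3}<1$. Hence $\Omega$ is starlike, and in particular univalent, in the unit disc. Since $\Omega=v\exp(-\sum c_nv^{2n}/2n)$, one has $|\Omega|>\Omega(1)$ on the unit circle, except at $\pm1$. This proves the first claim.

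As $v\to1$ in any sector, $g=3/2+O(|(1-v)\log(1-v)|)$. So $\Omega'$ has a finite non-zero limit, which proves the second claim. Finally, $g'\to\infty$, so $v^3/g$ is bounded near $\eta=0$ but has an unbounded derivative. Such a function cannot be single-valued.
\proofend

\begin{proposition} \label{fast}
There is an absolute constant $p$ such that, for every integrable oval other than an ellipse, $H<\infty$ and $\mu(y)(H-y)^p$ is bounded.
\end{proposition}

\proof Suppose that for every integer $p\ge10$ there is an oval, not an ellipse, violating the claim. We rescale these ovals and let $p\to\infty$. The constants $C,C',C''$ below are absolute.

{\it Rescaling.} For $Y<H$, let $y$ maximize $\mu(y)(Y-y)^p$ on $[0,Y]$. This maximum, divided by $Y^p$, tends to infinity as $Y\to H$. For $H=\infty$, this is because a non-constant periodic entire function grows at least exponentially. Set
$$
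\ell=(Y-y)/p,\qquad\theta=\mu(y)^{-1/2},\qquad\Lambda=\ell/\theta.
$$
Then $\theta\to0$ and $\Lambda\to\infty$ as $Y\to H$. Fix $y_0>0$ such that $U$ is holomorphic for $|\im x|\le2y_0$ and small $t$, and let $D_0=(y-y_0)/\ell$. The convex function $\log\mu$ has the derivative $1/\ell$ at $y$, so $D_0\ge\log(\mu(y)/\mu(y_0))\to\infty$. For each $p$ we take $Y$ very close to $H$; in particular, $\Lambda,D_0\ge p$.

Choose $x_*$ with $\im x_*=y$ and $|k(x_*)|=\mu(y)$, and introduce new variables by
$$
x=x_*+\ell\xi,\qquad t=\theta\tau,\qquad\phi=x_*+\ell\psi,\qquad r=\theta\rho.
$$
Denote the rescaled conjugacy by $U_p:(\xi,\tau)\mapsto(\psi,\rho)$. By the choice of $y$, the function $k_p(\xi)=\theta^2k(x)$ satisfies
\begin{equation} \label{major}
|k_p(0)|=1,\qquad|k_p(\xi)|\le\theta^2\mu(\im x)\le(1-\im\xi/p)^{-p}\quad{\rm for}\ \ 0\le\im x<Y.
\end{equation}
Any limit of the $k_p$ is entire and bounded by $|e^{-i\xi}|$, with equality at $0$. After passing to a subsequence and making a real shift of $\xi$, we have $k_p\to-e^{-i\xi}$.

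{\it The limit flow.} Put $v=\rho e^{-i\psi/2}$. On the scale $\theta$, the curvature is $k_p(\psi+\sigma/\Lambda)=k_p(\psi)+k_p'(\psi)\sigma/\Lambda+O(\Lambda^{-2})$. By (\ref{hyperbola}) and the implicit function theorem,
\begin{equation} \label{euler}
T={\rm Id}+\frac2\Lambda\bigl(X+o(1)\bigr),\qquad X=(e^{i\psi/2}\ath v,\ X_2),
\end{equation}
with a holomorphic function $X_2$. This holds locally uniformly for $|v|<1$, and it continues along any path on which $v\ne0,\pm1$. The field $X$ preserves the form $\rho\,d\psi\wedge d\rho$. Hence it has the first integral $3\int_0^\rho\rho X_1\,d\rho=e^{3i\psi/2}g(v)$.

{\it Convergence far below $x_*$.} Let $|\tau|\le1$, $s=|\im\tau|>0$ and $D=-\im\xi$. For $|\im x|\le 2y_0$, one has $\rho-\tau=O(\theta^2)$ and $\psi-\xi=O(\theta)$. By (\ref{major}), $\theta^2=O(D_0^{-10})$. So, if $Y$ is close enough to $H$, these two errors are less than $D_0^{-8}$ and $D_0^{-4}$, respectively. Follow the orbits upward from the height $y_0$. By (\ref{major}), $|k_p|+|k_p'|\le CD^{-8}$ for $D\ge2$, and summing the errors in Lemma \ref{step} gives
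\begin{equation} \label{below}
|\psi-\xi|+|\rho-\tau|\le CD^{-4}s^{-2}\le1\qquad{\rm for}\quad C's^{-1/2}\le D\le D_0.
\end{equation}

The functions $\psi-\xi$ and $\rho-\tau$ are Laurent series in $\zeta=e^{-ix}$, and their parts with negative powers are small for $\im x\ge y_0$. Apply Lemma \ref{hartogs} to the remaining parts, with $\chi=\max(y_0,\,y-C'\ell s^{-1/2})$ on the circle $|\tau|=1$. Since $s^{-1/2}$ is integrable, the sequence $U_p$ is holomorphic and locally bounded for $\im\xi<-C''$, $|\tau|<1/2$. This now includes real $\tau$.

By (\ref{euler}), every limit $U_\infty$ satisfies $\tau\,\partial_\xi U_\infty=X(U_\infty)$. By (\ref{below}), for non-real $\tau$ it is asymptotic to $(\xi,\tau)$ as $\im\xi\to-\infty$. So the first integral equals $\tau^3$, and the differential equation reduces to $-\frac i2d\xi=v\,g^{-2/3}dv$. Thus the limit is given by
\begin{equation} \label{limit}
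\Omega(v)=\tau e^{-i\xi/2},\qquad\rho^3=\tau^3v^3/g(v).
\end{equation}
From now on let $|\tau-1/4|\le1/8$, and replace $\xi$ by $\eta=\xi+2i\log(\tau/\Omega(1))$. Then $v$ is the function $v(\eta)$ of Lemma \ref{model}.

{\it Convergence up to the line $\im\eta=0$ and through it.} By (\ref{euler}), the orbits of $T$ are Euler approximations to the flow of $X$. Hence the convergence $U_p\to U_\infty$ spreads along every segment of direction $\pm\tau$ along which $U_\infty$ continues with $v\ne0,\pm1$. For non-real $\tau$, this gives convergence in the whole half-plane $\im\eta<0$. Apply Lemma \ref{hartogs} to discs centered far below, whose radii almost reach the line $\im\eta=0$ except when $\tau$ lies on two short arcs near the real axis. Together with Vitali's theorem, this gives convergence for $\im\eta<0$ and all $|\tau-1/4|<1/8$.

Let $\eta_0$ be real and not in $2\pi{\mathbf Z}$. Take the half of the circle $|\tau-1/4|=1/16$ that is farthest from the real axis. For these $\tau$, the convergence spreads to a fixed disc $|\eta-\eta_0|<2b$. Apply Lemma \ref{hartogs} with the center $\eta_0-2ia$ and the radii $a$ and $b$, where $a$ is small. We get convergence in a full neighborhood of $(\eta_0,1/4)$.

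{\it The contradiction.} Take $\eta_0=\pm\delta$ with small $\delta>0$, and let $\tau=1/4$. For large $p$, we have continued $U$, and therefore $Z$, along two vertical lines up to $\im\eta=2\delta'$, where $0<\delta'<\delta$ does not depend on $p$. By Theorem \ref{nopatch}, the wall over $t=\theta/4$ is not lower than this height.

Let $M$ and $V$ be the half-sum and the half-difference of $Z(x\pm t,t)$. By (\ref{Z}), $r^3M_x=[V,V_x]\,V$. So $r^3$ is a single-valued meromorphic function of $x$ below the wall. On the other hand, $\tau$ is real, so the convergence spreads along the horizontal segment from $-\delta+i\delta'$ to $\delta+i\delta'$. Hence the continuations of the limit function $\rho^3$ above and below the point $\eta=0$ agree. This contradicts (\ref{limit}) and Lemma \ref{model}.
\proofend

Theorem \ref{analytic} and Propositions \ref{natural}, \ref{poles}, \ref{slow} and \ref{fast} together give the main result.

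\begin{theorem} \label{main}
There is an absolute constant $p$ with the following property. Let $\gamma$ be an integrable oval in its affine parameterization. Then either $\gamma$ is an ellipse, or there is $H$ with $0<H<\infty$ such that

(i) $\gamma$ extends holomorphically to the strip $|\im x|<H$;

(ii) $\gamma$ does not continue through any point of the boundary of this strip;

(iii) the maximum $\mu(y)$ of $|k|$ for $|\im x|\le y$ satisfies
$$
2\le\limsup_{y\to H}\frac{\log\mu(y)}{-\log(H-y)}\le p.
$$
\end{theorem}

For many ovals the second alternative can be excluded without computing the affine parameter.

\begin{theorem} \label{entire}
Let $\Sigma$ be a connected Riemann surface on which all bounded holomorphic functions are constant. Suppose that an arc of an integrable oval is parameterized by the restriction of a meromorphic map $\Gamma:\Sigma\to\C^2$ to an arc in $\Sigma$. Then the oval is an ellipse. This applies to algebraic ovals, with $\Sigma$ compact, and to ovals parameterized by entire or meromorphic functions, with $\Sigma=\C$.
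\end{theorem}

\proof Suppose that the second alternative of Theorem \ref{main} holds. Remove from $\Sigma$ the discrete set of the poles of $\Gamma$ and the zeros of the cubic differential $[d\Gamma,d^2\Gamma]$. Near a point of the arc, $\Gamma=\gamma\circ\phi$, where $d\phi^3=[d\Gamma,d^2\Gamma]$. The function $\phi$ continues along every path, with $d\phi\ne0$, and $\Gamma\circ\phi^{-1}$ then continues $\gamma$. By (ii), $\phi$ never leaves the strip.

After a loop, $\phi$ becomes $\omega\phi+a$ with $\omega^3=1$, and $\gamma(\omega x+a)=\gamma(x)$. By (ii) again, the map $x\mapsto\omega x+a$ preserves the strip. So $\omega=1$ and $a$ is a real period of $\gamma$. Thus $e^{i\phi}$ is a single-valued, bounded, non-constant holomorphic function. It extends over the removed points, contrary to the assumption on $\Sigma$.
\proofend

\end{document}
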